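\documentclass[11pt]{amsart}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The sharp form of Cheng's inequality]{The sharp form of Cheng's eigenvalue inequality\\ in dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best upper bound for every Laplace eigenvalue, in terms of the diameter, of a closed manifold with nonnegative Ricci curvature and dimension $n\geq5$. Cheng's classical bound is optimal only for the first eigenvalue. The optimal constants turn out to be those obtained for convex Euclidean domains by Kr\"oger and by Henrot and Michetti. Their reduction to one variable is not available on a manifold. We replace it by a sharp estimate for the first Dirichlet eigenvalue of a band, proved through a minimization problem for paths in $M\times\mathbb R$.
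\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n$ and diameter $D(M)$. The eigenvalues of $-\Delta$, repeated according to multiplicity, are
\[
0=\mu_0(M)<\mu_1(M)\leq\mu_2(M)\leq\cdots\to+\infty,
\]
and they are given by
\begin{equation}\label{minmax}
\mu_k(M)=\min_{\substack{E\subset H^1(M)\\ \dim E=k+1}}\ \max_{0\neq u\in E}\frac{\int_M|\nabla u|^2}{\int_Mu^2}.
\end{equation}
We write $\lambda_1(\Omega)$ for the first Dirichlet eigenvalue of an open set $\Omega$. Throughout, $N=n-1$, $\nu=\frac n2-1$, and $j_m=j_{\nu,m}$ is the $m$-th positive zero of the Bessel function $J_\nu$.

How large can $\mu_k(M)$ be when the diameter is prescribed? Under the assumption $\Ric\geq0$, S.~Y.~Cheng \cite{Ch} proved in 1975 that a ball of radius $R$ has $\lambda_1\leq j_1^2/R^2$. Placing $k+1$ disjoint balls along a diameter, he deduced
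\begin{equation}\label{cheng}
D(M)^2\mu_k(M)\leq4k^2j_1^2 .
\end{equation}
This inequality was revisited by A.~Hassannezhad, G.~Kokarev and I.~Polterovich \cite{HKP}, and extended to metric measure spaces by G.~B.~De Luca, N.~De Ponti, A.~Mondino and A.~Tomasiello \cite{DDMT}. Its constant is optimal only for $k=1$.

For the Neumann eigenvalues of convex domains in $\mathbb R^n$, the optimal constants were found by P.~Kr\"oger \cite{K}. A.~Henrot and M.~Michetti \cite{HM} gave a variational proof and extended the result to domains whose sections orthogonal to a diameter have a measure with a concave power. D.~Bucur, A.~Gentile and A.~Henrot \cite{BGH} recently added a sharp remainder term. All these results are Euclidean. Our main theorem shows that the same constants are the right ones in Cheng's setting.

\begin{theorem}\label{tmain}
Let $M$ be a closed connected manifold of dimension $n\geq5$ with $\Ric\geq0$, and let $k\geq1$. Then:
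\begin{itemize}
\item if $k$ is odd, $D(M)^2\mu_k(M)\leq4j_{\frac{n-2}2,\frac{k+1}2}^2$;
\item if $k$ is even, $D(M)^2\mu_k(M)\leq\big(j_{\frac{n-2}2,\frac k2}+j_{\frac{n-2}2,\frac{k+2}2}\big)^2$.
\end{itemize}
For every $n\geq5$ and $k\geq1$ the constant is optimal. It is approached by collapsing metrics of nonnegative sectional curvature on the sphere $\mathbb S^n$.
\end{theorem}

For large $k$ these constants behave like $\pi^2k^2$, whereas the one in \eqref{cheng} exceeds $(n-2)^2k^2$. We do not treat dimensions $n\leq4$; see Remark \ref{rlow}.

Theorem \ref{tmain} follows from an estimate for the region between two closed sets. To state it we use a weak bound on mean curvature, of the kind studied by B.~White \cite{W}. Put $H_\varphi=\operatorname{div}(\nabla\varphi/|\nabla\varphi|)$.

\begin{definition}
Let $h>0$. A closed set $A\subset M$ belongs to $\cM(h)$ if $H_\varphi(x)\leq h$ whenever $x\in A$, $\varphi$ is smooth near $x$, $\nabla\varphi(x)\neq0$, and $\varphi|_A$ has a local maximum at $x$.
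\end{definition}

\begin{theorem}\label{tband}
Let $M$ be as in Theorem \ref{tmain} and let $i\geq1$. If $A,A'\in\cM(N/j_i)$ are nonempty and $d(A,A')\geq j_{i+1}-j_i$, then
\[
\lambda_1\big(M\setminus(A\cup A')\big)\leq1 .
\]
\end{theorem}

The right-hand side is the first eigenvalue of the Euclidean shell with radii $j_i$ and $j_{i+1}$.

Let us describe the idea of the proof. In a convex domain one takes test functions of the coordinate along a diameter, and the Brunn--Minkowski inequality gives the concavity of the resulting one-dimensional profile. A manifold has no such coordinate, and we construct no test function in the band. If Theorem \ref{tband} fails, the band carries a positive supersolution $u$. We slide a log-concave weight $G$ along each curve $x$ crossing the band, take the largest value of $\int G(t)\,u(x(t_0+t))^{4/N}dt$ over $t_0$, and minimize over curves. This min--max problem has a dual form, which is a plain minimization over paths in $M\times\mathbb R$. Its second order optimality condition is a one-dimensional inequality, and we show that this inequality cannot hold.

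Minimizing a length weighted by a power of a supersolution is an idea of Y.~Shen and R.~Ye \cite{SY}. The exponent $4/(n-1)$ is the known threshold for the resulting diameter bounds, see \cite{AX}, and related band estimates appear in \cite{HKKZ,CS}. The new ingredient here is the sliding weight, which makes the argument exact on cones at the threshold exponent.

In Section \ref{s2} we reduce the bounds of Theorem \ref{tmain} to Theorem \ref{tband}. Section \ref{s3} studies the minimization problem and Section \ref{s4} the one-dimensional inequality. We conclude the proof in Section \ref{s5}, and Section \ref{s6} gives the collapsing examples.

\section{Links between $\mu_k(M)$ and the first eigenvalue of a band}\label{s2}

From now on $M$ is as in Theorem \ref{tmain}, so $N\geq4$. Let $A_\tau=\{d(\cdot,A)\leq\tau\}$, and let $B(p,t)$ denote the open ball.

\begin{lemma}\label{lM}
\begin{enumerate}
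\item The closure of any union of sets of $\cM(h)$ belongs to $\cM(h)$.
\item If $A\in\cM(N/a)$, then $A_\tau\in\cM(N/(a+\tau))$. A closed ball of radius $\tau$ belongs to $\cM(N/\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi$ have a local maximum at $x$ on the closure of the union. Subtracting $d(x,\cdot)^4$, we may assume that it is strict. Then $\varphi$ has local maxima on members of the union at points converging to $x$, and we pass to the limit.

(2) Let $\varphi|_{A_\tau}$ have a local maximum at $x$, with $|\nabla\varphi(x)|=1$. Then $d(x,A)=\tau$. Let $\gamma$ be a unit speed geodesic with $\gamma(0)=y\in A$ and $\gamma(\tau)=x$. Since $B(y,\tau)\subset A_\tau$, we have $\gamma'(\tau)=\nabla\varphi(x)$. For a small parallel normal field $X$ and a small number $\zeta$, consider the curve
\[
t\mapsto\exp_{\gamma(t)}\big((a+t)X(t)+\zeta\gamma'(t)\big).
\]
Its initial points $y'$ fill a neighborhood of $y$. Let $\tilde\varphi(y')$ be the value of $\varphi$ at the point of this curve at arclength $\tau$ from $y'$. Then $\tilde\varphi$ is smooth, $\nabla\tilde\varphi(y)=\gamma'(0)$, and $\tilde\varphi|_A$ has a local maximum at $y$. The second variation of length gives
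\[
Na\geq a^2H_{\tilde\varphi}(y)=(a+\tau)^2H_\varphi(x)-N\tau+\int_0^\tau(a+t)^2\Ric(\gamma',\gamma')\,dt .
\]
Hence $H_\varphi(x)\leq N/(a+\tau)$. For a ball, take $a=0$ and $\zeta=0$. The initial point is then fixed, the function of $X$ so obtained has a local maximum at $0$, and the same computation applies.
\end{proof}

Distance spheres have their mean curvature bounded from one side only. We obtain separating sets with bounds from both sides by Perron's method.

\begin{lemma}\label{lsep}
Let $d(p,q)=D$. For $0<t<D$ there is a set $E_t\in\cM(N/t)$ such that
\[
B(p,t)\subset E_t\subset M\setminus B(q,D-t),\qquad E_t':=\overline{M\setminus E_t}\in\cM\big(N/(D-t)\big).
\]
Moreover, $E_t\subset E_{t'}$ and $d(E_t,E'_{t'})\geq t'-t$ for $t<t'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lM}(1) there is a largest set $E_t\in\cM(N/t)$ disjoint from $B(q,D-t)$. By Lemma \ref{lM}(2) it contains $B(p,t)$, and $(E_t)_{t'-t}\subset E_{t'}$. This proves everything except the bound for $E_t'$.

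Suppose that $\varphi|_{E'_t}$ has a strict local maximum $0$ at $x$, with $H_\varphi(x)>N/(D-t)$. The closed ball $\overline B(q,D-t)$ lies in $E'_t$ and belongs to $\cM(N/(D-t))$, so it does not contain $x$. Take a small closed ball $\overline B$ centered at $x$, disjoint from it, on which $\nabla\varphi\neq0$ and $H_\varphi>0$. Take $\eta>0$ with $\varphi<-\eta$ on $E'_t\cap\partial B$, and set
\[
F=E_t\cup\big(\overline B\cap\{\varphi\geq-\eta\}\big).
\]
Let $\tilde\varphi|_F$ have a local maximum at $y$, with $\nabla\tilde\varphi(y)\neq0$. If $y\in E_t$, then $H_{\tilde\varphi}(y)\leq N/t$. Otherwise $y\in B$ and $\varphi(y)=-\eta$, so $H_{\tilde\varphi}(y)\leq-H_\varphi(y)<0$. Thus $F\in\cM(N/t)$, and $F=E_t$ by maximality. But $x$ is interior to $F$, which contradicts $x\in E'_t$.
\end{proof}

\begin{proposition}\label{pred}
Theorem \ref{tband} implies the inequalities of Theorem \ref{tmain}.
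\end{proposition}

\begin{proof}
Let $m=\lfloor\frac{k+1}2\rfloor$ and $m'=k+1-m$. Scale the metric so that $D=D(M)=j_m+j_{m'}$, and take $p,q$ at distance $D$. We must show that $\mu_k(M)\leq1$. Let $t_1<\dots<t_k$ be the numbers
\[
j_1,\ \dots,\ j_m=D-j_{m'},\ \dots,\ D-j_1 .
\]
Since $m\leq m'\leq m+1$, for each $l<k$ there is an $i$ with
\[
t_{l+1}-t_l=j_{i+1}-j_i,\qquad\min(t_l,D-t_{l+1})\geq j_i .
\]
By Lemma \ref{lsep} and Theorem \ref{tband}, the set $\Omega_l=M\setminus(E_{t_l}\cup E'_{t_{l+1}})$ has $\lambda_1\leq1$. So do $B(p,j_1)$ and $B(q,j_1)$, by Cheng's estimate for balls. Since $\Omega_l\subset E_{t_{l+1}}\setminus E_{t_l}$, these $k+1$ open sets are disjoint, and \eqref{minmax} gives the result.
\end{proof}

\section{Minimization over paths}\label{s3}

We first fix the notation for the model. Let
\[
a=j_i,\quad b=j_{i+1},\quad L=b-a,\quad\alpha=\frac4N\leq1,\quad c_N=\frac{N(N-2)}4=\nu^2-\frac14 .
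\]
For $t\in[0,L]$ put $r=a+t$, $V_+=c_N/r^2$ and $V_-(t)=V_+(L-t)$. Let $v_+$ be the multiple of $\sqrt r\,J_\nu(r)$ that is positive in $(0,L)$ and satisfies $\int v_+^2=1$, and let $v_-(t)=v_+(L-t)$. Since $a>\nu$, we have $\kappa:=1-c_N/a^2>0$. The Bessel equation and Sturm comparison give
\begin{equation}\label{model}
v_\pm''=(V_\pm-1)v_\pm\leq-\kappa v_\pm,\qquad\pi\leq L\leq\pi/\sqrt\kappa .
\end{equation}
Put $w=v_+v_-$ and $\psi=\log(v_+/v_-)$. The function $\psi$ is smooth on $[0,L]$ and odd about $L/2$, and
\begin{equation}\label{wronsk}
(w\psi')'=(V_+-V_-)w .
\end{equation}
The right-hand side is positive before $L/2$ and negative after it, so $\psi'>0$ in $(0,L)$. Our weights are
\[
G_\pm=v_\pm^{2-\alpha}.
\]
They are Lipschitz, $(\log G_\pm)''<0$, and $(\log G_\pm)'$ goes from $+\infty$ to $-\infty$.

\medskip
In the rest of this section we assume that Theorem \ref{tband} fails for $A$ and $A'$, and we set $\Omega=M\setminus(A\cup A')$. Dilating the metric slightly, we keep the hypotheses and the inequality $\lambda_1(\Omega)>1$, and we obtain $d(A,A')>L$. Fix $1<\lambda<\lambda_1(\Omega)$. The solution $u\in H^1_0(\Omega)$ of $-\Delta u-\lambda u=1$ is smooth and positive in $\Omega$. We replace $A,A'$ by $A_\eps,A'_\eps$ with $\eps$ small, as Lemma \ref{lM} allows, and we extend $u^\alpha$ from the new band to a smooth positive function $U$ on $M$. Then $A,A'\in\cM(N/a)$, $d(A,A')>L$, and
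\begin{equation}\label{super}
\Delta U\leq-\alpha\lambda U-\frac{1-\alpha}\alpha\,\frac{|\nabla U|^2}U\qquad\text{in }M\setminus(A\cup A').
\end{equation}

At each $x\notin A\cup A'$ there is a unit vector $e$ with $\langle\nabla U,e\rangle\leq0$ and $\nabla^2U(e,e)\leq-\frac\alpha n\min U$. Following the geodesic in this direction, we obtain the following descent property for small $\eps$, uniformly in $x$.
\begin{itemize}
\item[(D)] Every $x\notin A\cup A'$ is joined to a point where $U\leq U(x)-\eps$ by a curve of length $O(\sqrt\eps)$ on which $U\leq U(x)$.
\end{itemize}

Let $p_A(x)$ be the infimum of $\max_\Gamma U$ over curves $\Gamma$ from $x$ to $A$, and define $p_{A'}$ likewise. These functions are continuous and not smaller than $U$. Consider the closed subsets of $M\times\mathbb R$
\[
\cB=(A\times\mathbb R)\cup\{(x,P):P\geq p_A(x)\},\qquad\cB'=(A'\times\mathbb R)\cup\{(x,P):P\geq p_{A'}(x)\}.
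\]
Iterating (D), one reaches $A\cup A'$ from any point $x$ without exceeding the level $U(x)$. Let $c_*$ be the infimum of $\max_\Gamma U$ over curves from $A$ to $A'$. Then
\begin{equation}\label{basins}
\{P\geq U(x)\}\subset\cB\cup\cB',\qquad\cB\cap\cB'\subset\{P\geq c_*\}.
\end{equation}

Let $G$ be $G_+$ or $G_-$, and let $\delta>0$ be small. Put
\[
Q(t)=\int_\delta^tG,\qquad Q_1=Q(L-\delta),\qquad\cN(y,z)=\max_{0\leq t\leq L}\big(yG(t)-zQ(t)\big).
\]
The function $\cN$ is convex, positively homogeneous and nondecreasing in $y$. If $y\geq0$ and $(y,z)\neq0$, the maximum is attained at a single point $\theta$, so $\cN$ is differentiable there, with gradient $(G(\theta),-Q(\theta))$. For $y=0$ we have $\theta\in\{0,L\}$. For $y>0$ we have $G'(\theta)/G(\theta)=z/y$, and $\cN$ is smooth. Taking $t=0$ or $t=L$ shows that, for some $\eta=\eta(\delta)>0$,
\begin{equation}\label{coer}
\cN(y,z)\geq\eta|z|,\qquad\cN(y,z)\geq-Q_1z+\eta|z| .
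\end{equation}

\begin{definition}
A Lipschitz path $(x,P):[0,1]\to M\times\mathbb R$ is admissible if it starts in $\cB$, ends in $\cB'$, and $x$ has length at most $L+1$. Its cost is
\[
\cJ(x,P)=\int_0^1\cN\big((U(x)-P)_+|\dot x|,\dot P\big)\,d\tau+Q_1P(1).
\]
\end{definition}

The cost does not depend on the parametrization.

\begin{lemma}\label{lexist}
There is a nonconstant minimizer of $\cJ$ with $\max P<c_*$, such that $x(\tau)\notin A\cup A'$ and $P(\tau)<U(x(\tau))$ for $0<\tau<1$.
\end{lemma}

\begin{proof}
We first show that $\inf\cJ<Q_1c_*$. Take a smooth curve from $A$ to $A'$ on which $U\leq c_*+\eps$, and cut it into arcs of length at most $\sqrt\eps$. By (D) and \eqref{basins}, each subdivision point is joined to a point $y$ with $(y,c_*-\eps)\in\cB\cup\cB'$, by a curve of length $O(\sqrt\eps)$ on which $U\leq c_*+\eps$. The first subdivision point leads to $\cB$ and the last to $\cB'$. Hence some two consecutive ones yield an admissible path with $P\equiv c_*-\eps$ and cost at most $Q_1(c_*-\eps)+O(\eps^{3/2})$.

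Using the first inequality of \eqref{coer} before a maximum point of $P$, and the second one after it, we get
\begin{equation}\label{lower}
\cJ(x,P)\geq Q_1\max P+\eta\int_0^1|\dot P| .
\end{equation}
Suppose that $\max P=-R<0$. Then $x$ joins $A$ to $A'$, so it has length $\ell>L$. In the definition of $\cN$ choose $t(\tau)=\delta+\beta\int_0^\tau|\dot x|$, with $\beta=(L-2\delta)/\ell$. Integrating by parts,
\[
\cJ(x,P)\geq\int_0^1G(t)|\dot x|\big(U(x)-(1-\beta)P\big)\,d\tau\geq\frac{2\delta}L\,Q_1R .
\]
Thus $P$ and $\int|\dot P|$ are bounded along a minimizing sequence. Parametrized with $|\dot x|+|\dot P|$ constant, a subsequence converges uniformly. The integrand is continuous, nonnegative and convex in the velocities, so the limit is a minimizer. By \eqref{lower} it has $\max P<c_*$, and therefore it avoids $\cB\cap\cB'$.

Finally, restrict the path to the interval between its last visit to $\cB$ and its next visit to $\cB'$. By \eqref{coer} the cost does not increase, and \eqref{basins} gives the remaining properties.
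\end{proof}

We now write the first order optimality conditions. Along a curve we abbreviate $U(x(t))$ to $U$, and primes denote derivatives in $t$.

\begin{lemma}\label{lfirst}
The minimizer can be parametrized by $t\in[\delta,L-\delta]$ so that $|x'|=1$ and $P'=(U-P)G'/G$. The function $\omega=G\,(U-P)$ is positive in the open interval, the path is smooth where $\omega>0$, and
\begin{equation}\label{EL}
\omega'=GU',\qquad\nabla_t(\omega x')=G\nabla U,\qquad\cJ(x,P)=\int_\delta^{L-\delta}GU\,dt .
\end{equation}
If $\omega(\delta)>0$ then $x(\delta)\in A$, and if $\omega(L-\delta)>0$ then $x(L-\delta)\in A'$. At least one of these two values of $\omega$ is zero.
\end{lemma}

\begin{proof}
Parametrize with $|\dot x|+|\dot P|$ constant, and let $\theta(\tau)$ be the maximizer in $\cN$ along the path. For Lipschitz $\phi$, dominated convergence gives
\[
\frac d{d\eps}\Big|_{\eps=0}\cJ(x,P+\eps\phi)=\int_0^1\big(-G(\theta)|\dot x|\phi-Q(\theta)\dot\phi\big)\,d\tau+Q_1\phi(1).
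\]
This vanishes when $\phi$ has compact support in $(0,1)$. Hence $q=Q(\theta)$ is Lipschitz, $\dot q=G(\theta)|\dot x|$, and for general $\phi$ the derivative equals
\[
q(0)\phi(0)+(Q_1-q(1))\phi(1).
\]
Raising $P$ preserves admissibility, so $q(0)\geq0$ and $q(1)\leq Q_1$. It follows that $\theta\in[\delta,L-\delta]$, that $\dot\theta=|\dot x|$, and that $\dot P=(U-P)|\dot x|\,G'(\theta)/G(\theta)$. In particular $|\dot x|$ is bounded below, and $x$ has length less than $L$.

Next we lower $P$ by a constant $\eps$. If $x(0)\in A$, the new initial point is still in $\cB$. If not, then $P(0)=U(x(0))$, and (D) leads from $x(0)$ to a point $y$ with $(y,P(0)-\eps)\in\cB\cup\cB'$. This point is not in $\cB'$, for otherwise $(x(0),P(0))$ would lie in $\cB\cap\cB'$. So we restore admissibility by adding the descent curve at the constant level $P(0)-\eps$, at a cost $O(\eps^{3/2})$. We treat the other end in the same way. Minimality now gives $q(0)+Q_1-q(1)\leq0$. Hence $\theta$ runs from $\delta$ to $L-\delta$, and we take $t=\theta$.

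The first identity of \eqref{EL} follows from the equation for $P$. The third follows by integrating $(U-P)G-QP'$ by parts. Variations of $x$ give the second one in the weak sense, and smoothness follows where $\omega>0$. At an endpoint with $P<U$, membership in $\cB$ or $\cB'$ means membership of $x$ in $A$ or $A'$. This cannot occur at both ends, because $d(A,A')>L$.
\end{proof}

The next lemma is the second order condition, and it is where the curvature enters.

\begin{lemma}\label{lsecond}
Assume that $\omega(L-\delta)=0$. For every smooth positive $\xi$ on $[0,L]$ there is $C$, independent of $\delta$, such that
\[
\int_\delta^{L-\delta}G\xi^2\Big(\alpha\lambda U+\frac{1-\alpha}\alpha\frac{U'^2}U\Big)
\leq\int_\delta^{L-\delta}\big((G\xi^2)'U'+N\omega\xi'^2\big)+\frac Na\,\omega(\delta)\xi(\delta)^2+C\delta .
\]
\end{lemma}

\begin{proof}
Let $f$ be a smooth function that vanishes near each endpoint where $\omega=0$. Let $e_1,\dots,e_N$ be an orthonormal frame of the normal bundle of $x$, parallel in that bundle. Put $\Pi=U-P$ and $\mathbf k=\nabla_tx'$. By \eqref{EL}, $\Pi\,\mathbf k$ is the normal component of $\nabla U$.

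Keep $P$ fixed and consider $x_z=\exp_x(zfe_l)$ and $y_z=(U(x_z)-P)|x_z'|$. At $z=0$ we have, pointwise in $t$,
\begin{align*}
\partial_zy_z&=f\langle\nabla U-\Pi\,\mathbf k,e_l\rangle=0,\\
\partial_z^2y_z&=f^2\big(\nabla^2U(e_l,e_l)-2\Pi\langle\mathbf k,e_l\rangle^2\big)+\Pi\big(f'^2-f^2\sec(e_l,x')\big).
\end{align*}
Since the first derivative vanishes, the second variation of the cost is $\int G\,\partial_z^2y_z$. We sum over $l$ and use $\nabla^2U(x',x')=U''-\Pi|\mathbf k|^2$. The sum is
\[
S=\int Gf^2\big(\Delta U-U''-\Pi|\mathbf k|^2-\Pi\Ric(x',x')\big)+N\omega f'^2\leq\int Gf^2(\Delta U-U'')+N\omega f'^2 .
\]

If $\omega(\delta)=0$, the endpoints are fixed and $S\geq0$. If $\omega(\delta)>0$, assume $f(\delta)>0$ and consider the curves $\exp_x\big(f(\sum z_le_l+\zeta x')\big)$. Their initial points fill a neighborhood of $x(\delta)\in A$. Let $-\varphi$ be the cost, regarded as a function of the initial point. Then $\varphi|_A$ has a local maximum at $x(\delta)$, and $\nabla\varphi=\omega(\delta)x'(\delta)$ there, by \eqref{EL}. Since $A\in\cM(N/a)$, in both cases
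\[
S+\frac Na\,\omega(\delta)f(\delta)^2\geq0 .
\]

Take $f=\xi\chi$, where $\chi$ is a monotone logarithmic cutoff at each endpoint where $\omega=0$. As $\omega$ is Lipschitz, $\int\omega\chi'^2\to0$ when the cutoff shrinks. Integrate the term in $U''$ by parts. The boundary term and the terms containing $(\chi^2)'$ are $O(\delta)$, because $|U'|\leq\max|\nabla U|$ and $G=O(\delta)$ near both endpoints. We conclude by \eqref{super} and $|\nabla U|\geq|U'|$.
\end{proof}

\section{The one-dimensional problem}\label{s4}

We now study the inequality of Lemma \ref{lsecond} in the limit $\delta=0$.

\begin{definition}\label{dstable}
Let $v$ be $v_+$ or $v_-$, and let $G=v^{2-\alpha}$. A positive Lipschitz function $U$ on $[0,L]$ is a stable profile for $v$ if $\omega(t):=-\int_t^LGU'\geq0$ and if, for some $\lambda>1$ and all positive Lipschitz $\xi$,
\begin{equation}\label{stable}
\int_0^LG\xi^2\Big(\alpha\lambda U+\frac{1-\alpha}\alpha\frac{U'^2}U\Big)\leq\int_0^L\big((G\xi^2)'U'+N\omega\xi'^2\big)+\frac Na\,\omega(0)\xi(0)^2 .
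\end{equation}
\end{definition}

\begin{lemma}\label{lZ}
Let $U$ be a stable profile for $v=v_\pm$, and define $Z>0$ by $U=v^\alpha r^{-2}Z^2$. Then
\begin{equation}\label{eqZ}
\int_0^Lv^2\Big(\frac{N(N-4)}4Z'^2+(V_\pm-V_+)Z^2\Big)<0 .
\end{equation}
In particular there is no stable profile for $v_+$.
\end{lemma}

\begin{proof}
Take $\xi=r$. Since $\int\omega+a\omega(0)=-\int rGU'$, the right-hand side of \eqref{stable} equals $\int((r^2G)'-NrG)U'$. Put
\[
m=r^2GU=v^2Z^2,\qquad y=\frac{v'}v-\frac N{2r},\qquad\zeta=\frac{Z'}Z .
\]
Because $\alpha N=4$, we have $U'/U=\alpha y+2\zeta$ and $(r^2G)'-NrG=(2-\alpha)\,y\,r^2G$. After division by $\alpha$, \eqref{stable} becomes
\[
\int_0^Lm\Big(\lambda-y^2-2y\zeta+\frac{N(N-4)}4\zeta^2\Big)\leq0 .
\]
By \eqref{model}, $(my)'=m\,(y^2+2y\zeta+V_\pm-1-V_+)$. Moreover $y>0$ near $0$ and $y<0$ near $L$, so $\int_\eps^{L-\eps}(my)'\leq0$ for small $\eps$. Letting $\eps\to0$ and using $\lambda>1$, we obtain \eqref{eqZ}.
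\end{proof}

Stable profiles for $v_-$ are close to the radial solution on a cone, which has more of its mass on the left. The precise statement we need is the following.

\begin{proposition}\label{pcomp}
Every stable profile $U$ for $v_-$ satisfies $\int_0^LG_+U<\int_0^LG_-U$.
\end{proposition}

The gradient term in \eqref{eqZ} disappears for $N=4$, so we treat this case separately.

\begin{proof}[Proof for $N\geq5$]
Let $d\mu=v_-^2dt$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. By concavity of the power $1-\alpha/2$,
\[
(G_+-G_-)U\,dt=\big(e^{(2-\alpha)\psi}-1\big)r^{-2}Z^2d\mu\leq\big(1-\tfrac\alpha2\big)(e^{2\psi}-1)\,r^{-2}Z^2d\mu .
\]
So, with $f=1-e^{2\psi}$, it is enough to prove that
\[
I:=\int V_+fZ^2\,d\mu>0 .
\]
Set
\[
\gamma=\frac{V_+(0)}{3\kappa},\qquad\sigma=\frac{V_+(0)-V_+(L)}\kappa .
\]
We use three facts.

(a) Lavine's theorem \cite{La} says that the first two Dirichlet eigenvalues of $-d^2/dt^2+V$ on $(0,L)$ differ by at least $3\pi^2/L^2$ when $V$ is convex. Applied to $V_-$, together with \eqref{model}, it gives $\|z\|^2\leq\|z'\|^2/(3\kappa)$ whenever $\int z\,d\mu=0$.

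(b) The function $v_+^2+v_+'^2/(1-V_+)$ is nonincreasing. Hence $e^{2\psi}\leq v_+'(L)^2/v_+'(0)^2\leq1+\sigma$.

(c) By \eqref{wronsk}, $(v_-^2\psi')'=(V_+-V_--\psi'^2)v_-^2$. Therefore
\[
\|\phi'-\psi'\phi\|^2=\|\phi'\|^2+\int(V_+-V_-)\phi^2d\mu
\]
whenever $\|\phi'\|<\infty$ and $v_-\phi$ is bounded. Taking $\phi=1$ and reflecting about $L/2$, we get $\|\psi'\|^2=\int V_+(v_-^2-v_+^2)\,dt=\int V_+f\,d\mu$.

Normalize $Z=1+z$ with $\int z\,d\mu=0$. By \eqref{eqZ}, (c), the triangle inequality and (a),
\[
\frac{N-2}2\|z'\|\leq\|Z'-\psi'Z\|\leq\|\psi'\|+\|z'-\psi'z\|\leq\|\psi'\|+\sqrt{1+\sigma/3}\,\|z'\| .
\]
The bounds below show that $K:=\big(\frac{N-2}2-\sqrt{1+\sigma/3}\big)^{-1}$ is positive, so $\|z'\|\leq K\|\psi'\|$.

Next, $\int f\,d\mu=0$ and $f\geq-\sigma$. By (b) and the symmetry of $\psi'$,
\[
\|f'\|^2=4\int e^{2\psi}\psi'^2v_+^2\,dt\leq4(1+\sigma)\|\psi'\|^2 .
\]
Expanding $Z^2$ and applying (a) to $f$ and $z$, we find
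\begin{equation}\label{Ibound}
I\geq\|\psi'\|^2\big(1-4\gamma K\sqrt{1+\sigma}-\gamma\sigma K^2\big).
\end{equation}

It remains to bound the constants. We have $\gamma=c_N/(3(a^2-c_N))$ and $\sigma\leq3\gamma$. If $N=5$, then $a\geq j_{2,1}>5$, so $\gamma<0.06$, $\sigma<0.18$ and $K<2.13$.

If $N\geq6$, we use the bound $j_{\nu,1}>\nu+1.85\,\nu^{1/3}$ of Qu and Wong \cite{QW}. Since $\nu\geq5/2$, it gives
\[
a^2-c_N\geq3.7\,\nu^{4/3}+3.42\,\nu^{2/3}+\tfrac14\geq7.1\,\nu+\tfrac14\geq3N .
\]
Hence $\gamma\leq(N-2)/36$. By \eqref{model},
\[
\sigma\leq\frac{2c_NL}{a^3\kappa}\leq\frac{2\pi c_N}{(a^2-c_N)^{3/2}}\leq\frac{2\pi}{3.7^{3/2}}<0.89,
\]
and so $K\leq(\frac{N-2}2-1.14)^{-1}$.

In all cases $\gamma K<0.13$, $\sigma<0.89$ and $\sigma K<1.05$. The bracket in \eqref{Ibound} is therefore at least $1-0.13\,(5.5+1.05)>0$.
\end{proof}

\begin{proof}[Proof for $N=4$]
Now $\alpha=1$, $G_\pm=v_\pm$ and $V_+=2/r^2$. Assume, for a contradiction, that $\int(v_+-v_-)U\geq0$.

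{\bf 1st step:} a sufficient condition. Take $\xi^2=r^2\Theta$ in \eqref{stable}, and put $\phi=\Theta v_-$. We have $\xi'^2=(r\Theta)'+r^2\Theta'^2/(4\Theta)$, so an integration by parts gives
\[
\lambda\int r^2\phi\,U\leq\int(r^2\phi'-2r\phi)U'+\int\omega r^2\frac{\Theta'^2}\Theta .
\]
With $h(t)=\int_0^tr^2\leq tr^2$, the concavity of $v_-$ gives $\int\omega r^2=\int(hv_-)'U\leq2\int r^2v_-U$. If $\phi'$ is Lipschitz, we integrate by parts again and use $\phi'(0)\geq0\geq\phi'(L)$. Writing $\Theta=e^\psi g$, so that $\phi=v_+g$, we get
\[
\int r^2U\,\frac{(v_+^2g')'}{v_+}<2\sup\frac{\Theta'^2}\Theta\int r^2v_-U .
\]
Thus we reach a contradiction if, for some $\eps$, we find a positive $g$ with
\begin{equation}\label{need}
(v_+^2g')'\geq\mathcal R:=w\big(1.1\,\eps^2+25\,V_+(e^\psi-1)\big),\qquad2\sup\frac{\Theta'^2}\Theta\leq1.1\,\eps^2 .
\end{equation}

{\bf 2nd step:} estimates for $\psi$. We use the variable $y=t-L/2$, and set $\rho=a+L/2$ and $\eps=8/\rho^3$. Since $a\geq j_{3/2,1}>4.49$, we have
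\[
V_\pm<0.1,\qquad\kappa>0.9,\qquad|y|<1.66,\qquad\rho>6.06,\qquad\eps<0.036 .
\]
As $V_+-V_-=-8\rho y/(\rho^2-y^2)^2$, it follows that $\eps|y|\leq|V_+-V_-|\leq1.17\,\eps|y|$.

The function $w$ is even in $y$ and $(\log w)''\leq-1.8$. Hence $Y(y):=\int_{|y|}^{L/2}sw(s)\,ds\leq w(y)/1.8$. By \eqref{wronsk},
\begin{equation}\label{psib}
\eps Y\leq w\psi'\leq1.17\,\eps Y,\qquad\psi'\leq0.65\,\eps,\qquad|\psi|\leq0.65\,\eps|y|<0.039 .
\end{equation}

Let $\langle\cdot\rangle$ be the average with weight $w$. We have
\[
\frac{(\sqrt w)''}{\sqrt w}=\frac{V_++V_-}2-1-\frac{\psi'^2}4\geq-1,
\]
so $w/\cos^2y$ is nondecreasing on $[0,\pi/2)$. Comparing with the weight $\cos^2y$ gives $\langle y^2\rangle\geq\frac{\pi^2}{12}-\frac12>0.32$. Consequently $\langle|y|\rangle>0.19$, and $\langle\psi'\rangle\geq\eps\langle y^2\rangle>0.32\,\eps$ by \eqref{psib}.

By \eqref{wronsk}, $\langle(V_--V_+)\psi\rangle=\langle\psi'^2\rangle$. The Poincar\'e inequality for a weight with $(\log w)''\leq-1.8$, see \cite{BL}, gives $\langle\psi^2\rangle\leq\langle\psi'^2\rangle/1.8$. Separating odd and even parts,
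\begin{align*}
\langle V_+(1-e^\psi)\rangle&=\tfrac12\langle(V_--V_+)\sinh\psi\rangle-\tfrac12\langle(V_++V_-)(\cosh\psi-1)\rangle\\
&\geq\tfrac12\langle\psi'^2\rangle-0.051\langle\psi^2\rangle\geq0.47\langle\psi'^2\rangle>0.048\,\eps^2 .
\end{align*}
Therefore $\int_0^L\mathcal R<0$.

{\bf 3rd step:} construction of $g$. The function $\mathcal R/w$ is increasing for $y<0$ and positive for $y\geq0$. So $\mathcal R$ changes sign once, and $\cK(t):=\max(\int_t^L\mathcal R,0)$ satisfies $-\cK'\geq\mathcal R$. Define $g$ by $v_+^2g'=-\cK$ and $g=1$ at $t=L$. This gives the first condition in \eqref{need}.

For $y\leq0$, using $\int_0^L\mathcal R<0$ and \eqref{psib},
\[
\cK\leq\frac{50}{a^2}\,0.65\,\eps Y\leq1.62\,\eps Y .
\]
For $y\geq0$ we have $\int_y^{L/2}w\leq Y/\langle|y|\rangle$, so
\[
\cK\leq\Big(\frac{50}{\rho^2}\cdot1.04\cdot0.65+\frac{1.1\,\eps}{0.19}\Big)\eps Y\leq1.62\,\eps Y .
\]
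In particular $\cK=O(v_+^3)$. Since also $\cK'=O(v_+^2)$, the function $\phi'$ is Lipschitz. As $v_+^2=we^\psi$, \eqref{psib} gives $0\leq-g'\leq1.7\,\psi'$. Hence $1\leq g\leq1.14$, $\Theta\leq1.2$ and $|\Theta'/\Theta|\leq\psi'$. Thus $2\Theta'^2/\Theta\leq2.4\,(0.65\,\eps)^2<1.1\,\eps^2$, which is the second condition in \eqref{need}.
\end{proof}

\section{Sharp upper bounds for $D(M)^2\mu_k(M)$}\label{s5}

By Proposition \ref{pred}, the inequalities of Theorem \ref{tmain} will follow once Theorem \ref{tband} is proved.

\begin{proof}[Proof of Theorem \ref{tband}]
Assume that it fails, and use the setting of Section \ref{s3}.

Consider a sequence $\delta\to0$ and minimizers for $G=v^{2-\alpha}$ with $\omega(L-\delta)=0$. The functions $U(x(t))$ are uniformly Lipschitz and bounded away from $0$ and $\infty$. Along a subsequence they converge uniformly, and their derivatives converge weakly. In Lemma \ref{lsecond} the left-hand side is lower semicontinuous under this convergence, and the right-hand side converges. So the limit satisfies \eqref{stable} for smooth $\xi$, and for Lipschitz $\xi$ by approximation. It is thus a stable profile for $v$.

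Let $J_\pm(\delta)$ be the minimal cost for the weight $G_\pm$, and let $\cN_\pm$ be the corresponding functions $\cN$. The number $Q_1$ is the same for both weights, and
\[
\cN_\mp(y,-z)=\cN_\pm(y,z)+Q_1z .
\]
Hence reversing paths preserves the cost, while exchanging $A$ with $A'$ and $G_+$ with $G_-$. After exchanging $A$ and $A'$ if necessary, we may assume that $J_-(\delta)\leq J_+(\delta)$ along a sequence $\delta\to0$.

Let $(x,P)$ be the minimizers for $G_-$. If $\omega(\delta)=0$ along a subsequence, the reversed paths produce a stable profile for $v_+$, which contradicts Lemma \ref{lZ}. So for small $\delta$ we have $\omega(\delta)>0$. By Lemma \ref{lfirst}, $x(\delta)\in A$ and $\omega(L-\delta)=0$.

We use the same curve as a competitor for $G_+$. The ratio $R=G_+/G_-=e^{(2-\alpha)\psi}$ is increasing, so
\[
\omega_+(t):=-\int_t^{L-\delta}G_+U'=R(t)\omega(t)+\int_t^{L-\delta}R'\omega\geq0 .
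\]
Put $P_+=U-\omega_+/G_+$. The path $(x,P_+)$ starts in $A\times\mathbb R$ and has the same final point as $(x,P)$, so it is admissible. It satisfies $P_+'=(U-P_+)G_+'/G_+$, so its cost for $G_+$ is $\int G_+U$, as in \eqref{EL}. Therefore
\[
\int_\delta^{L-\delta}G_+U\geq J_+(\delta)\geq J_-(\delta)=\int_\delta^{L-\delta}G_-U .
\]
Letting $\delta\to0$, we obtain a stable profile for $v_-$ with $\int G_+U\geq\int G_-U$. This contradicts Proposition \ref{pcomp}.
\end{proof}

\section{Collapsing examples}\label{s6}

We finish the proof of Theorem \ref{tmain} by showing that its constants cannot be lowered. We use the optimal profiles of \cite{K,HM}. Let $m,m'$ be as in Proposition \ref{pred}, and put
\[
D=j_m+j_{m'},\qquad h(t)=\min\Big(\frac t{j_m},\frac{D-t}{j_{m'}}\Big),\quad0\leq t\leq D .
\]
The functions $t^{-\nu}J_\nu(t)$ on $[0,j_m]$ and $(D-t)^{-\nu}J_\nu(D-t)$ on $[j_m,D]$ both have a simple zero at $t=j_m$. Suitable multiples of them form a $C^1$ solution of $-(h^Nf')'=h^Nf$ with the natural boundary conditions. It has $m+m'-1=k$ interior zeros. By Sturm's oscillation theorem, the $k$-th nonzero eigenvalue of the interval with density $h^N$ equals $1$.

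Smoothing the corners of $\min(t,D-t,\eps h+\eps^2)$, we obtain smooth concave functions $h_\eps$, equal to $t$ near $0$ and to $D-t$ near $D$, with $h_\eps/\eps\to h$ uniformly. The metrics
\[
dt^2+h_\eps(t)^2g_{\mathbb S^{n-1}}
\]
are smooth on $\mathbb S^n$ and have diameter $D$. Their sectional curvature is nonnegative, since $h_\eps''\leq0$ and $|h_\eps'|\leq1$. With normalized volumes, they converge in the measured Gromov--Hausdorff sense to the interval $[0,D]$ with density proportional to $h^N$. Under such a convergence, with dimension fixed, diameter bounded and Ricci curvature bounded below, every eigenvalue converges, by the theorem of Cheeger and Colding \cite[Section 7]{CC}. Hence $D^2\mu_k\to(j_m+j_{m'})^2$, and the proof of Theorem \ref{tmain} is complete.

\begin{remark}\label{rlow}
The restriction on the dimension comes from the coefficient $N(N-4)/4$ in \eqref{eqZ}, which is negative for $n=4$. We do not know whether the inequalities of Theorem \ref{tmain} hold in that dimension. For $n\leq3$ one has $c_N\leq0$, the problem is of a different nature, and we do not discuss it here.
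\end{remark}

\end{document}
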